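\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fil}{\mathcal{F}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mubar}{\overline{\mu}}
\DeclareMathOperator{\slope}{slope}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On Sprind\v zuk's problem for forms of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

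\begin{document}

\begin{abstract}
In 1998, Kleinbock and Margulis proved Sprind\v zuk's conjecture on the small values at integer points of linear forms whose coefficients lie on a manifold. We solve the corresponding problem for forms of any degree. Let $X$ be a projective variety of dimension $D$ defined over $\Q$, and let $(F_s)$ be a real analytic family of forms of degree $k$ without a common zero in $X(\CC)$. We show that for almost every $s$ and every $\beta>k(D+1)$, the inequality $\abs{F_s(x)}\le\norm x^{k-\beta}$ holds for only finitely many rational points $x$ of $X$. When $X$ is a projective space, the exponent $k(D+1)$ is optimal for all $k$ and $D$. We also treat weighted systems and products of forms. For nondegenerate families of linear forms on a smooth isotropic quadric of dimension $D\ge4$, we show that the optimal exponent is $D$. In particular, almost every plane of a nondegenerate family of planes of $\R^4$ has exponent at most $4$ for Schmidt's first angle.
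\end{abstract}

\maketitle

\section{Introduction}

Metric Diophantine approximation on manifolds asks how small a linear form can be at integer points when its coefficients depend on a few parameters. We consider this question when the form is no longer linear, or when the integer points have to satisfy polynomial equations.

Let $N\ge2$ and let $X\subset\PP^{N-1}$ be a nonempty closed algebraic subset defined over $\Q$. Denote by $D$ its dimension and by $X(\Z)$ the set of primitive vectors of $\Z^N$ which represent a point of $X$. The Euclidean norm is written $\norm\cdot$. For a real form $F$ of degree $k\ge1$ in $N$ variables, the \emph{exponent} $\mu_X(F)$ is the supremum of the numbers $\beta>0$ such that
\[\abs{F(x)}\le\norm x^{k-\beta}\]
has infinitely many solutions $x\in X(\Z)$. It is $0$ if there is no such $\beta$.

By a \emph{family} $(F_s)_{s\in U}$ we mean forms of a fixed degree whose coefficients are real analytic functions on a connected open subset $U$ of some $\R^p$. The family is \emph{nondegenerate} if these functions are linearly independent over $\R$, that is, if the $F_s$ span the space of all real forms of that degree. Let $\mubar(X,k)$ be the least number such that, for every nondegenerate family of degree $k$, one has $\mu_X(F_s)\le\mubar(X,k)$ for almost every $s$.

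\begin{problem}\label{pb}
Find the value of $\mubar(X,k)$, and first of all that of $\mubar(\PP^{N-1},k)$.
\end{problem}

For linear forms on a projective space, the answer was conjectured by Sprind\v zuk and proved in \cite{KM}.

\begin{theorem}[Kleinbock and Margulis, 1998]\label{thKM}
One has $\mubar(\PP^{N-1},1)=N$.
\end{theorem}

A form of degree $k$ is a linear form in the monomials of degree $k$, so Theorem \ref{thKM} gives
\[\mubar(X,k)\le k\binom{N+k-1}{k}.\]
To our knowledge, this linearisation is the only bound available for arbitrary nondegenerate families. Theorem \ref{thKM} has been extended to systems of linear forms by Beresnevich, Kleinbock and Margulis \cite{BKM15}, and by Aka, Breuillard, Rosenzweig and de Saxc\'e \cite{ABRS}. Nonlinear problems have been studied for families given by the action of a large group: see \cite{AM} for random polynomials, and \cite{GGN,KY} for random linear forms on quadrics.

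For a single form with \emph{algebraic} coefficients, the exponent $k(D+1)$ is known from the work of Faltings and W\"ustholz \cite{FW}, Corvaja and Zannier \cite{CZ}, and Evertse and Ferretti \cite{EF}. The last two papers reduce the question to Schmidt's Subspace Theorem. Breuillard and de Saxc\'e \cite{BS} have proved a linear subspace theorem for manifolds, which offers a similar route for families whose Zariski closure is defined over $\overline\Q$. Our main result needs no arithmetic assumption on the family, and its proof uses no subspace theorem.

\begin{theorem}\label{thmain}
Let $(F_s)$ be a family of forms of degree $k$ such that no point of $X(\CC)$ is a zero of all the $F_s$. Then $\mu_X(F_s)\le k(D+1)$ for almost every $s$. Moreover, for all $N\ge2$ and $k\ge1$,
\[\mubar(\PP^{N-1},k)=kN.\]
\end{theorem}

By the Borel--Cantelli lemma, almost every form of degree $k$ has exponent at most $N$ on $\PP^{N-1}$. Thus, for $k\ge2$, nondegenerate families do not inherit the generic exponent. This happens even with nonsingular forms (Proposition \ref{propsmooth}).

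The same method applies to products, and gives a metric counterpart of the inequality of \cite{CZ,EF}, with no exceptional subvariety. Families $(F_{1,s}),\ldots,(F_{q,s})$ on the same set $U$ are said to be \emph{in general position on $X$} if, for every irreducible closed subset $Y$ of $X(\CC)$ and every choice of $r\le\dim Y+1$ distinct indices, there is an $s$ for which the corresponding $r$ forms cut out a subset of $Y$ of dimension $\dim Y-r$. Here and below, $\dim\emptyset=-1$.

\begin{theorem}\label{thprod}
Let $(F_{1,s}),\ldots,(F_{q,s})$ be families of degrees $k_1,\ldots,k_q$ in general position on $X$. For almost every $s$ and every $\epsilon>0$, only finitely many $x\in X(\Z)$ satisfy
\[\prod_{i=1}^q\frac{\abs{F_{i,s}(x)}^{1/k_i}}{\norm x}\le\norm x^{-(D+1+\epsilon)}.\]
\end{theorem}

On a quadric, the bound $D+1$ can be lowered, and we solve Problem \ref{pb} for linear forms as soon as $D\ge4$.

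\begin{theorem}\label{thquad}
Let $N\ge6$ and let $X\subset\PP^{N-1}$ be a smooth quadric hypersurface over $\Q$ with a rational point. Then
\[\mubar(X,1)=N-2.\]
\end{theorem}

These results apply to the approximation of subspaces introduced by Schmidt \cite{Sch}. Let $A$ and $B$ be subspaces of $\R^n$ of dimensions $d$ and $e$, with $d+e\le n$, and let $\psi_1(A,B)\le\cdots\le\psi_{\min(d,e)}(A,B)$ be the sines of their canonical angles. The height $H(B)$ of a rational subspace is the norm of a primitive integer vector of Pl\"ucker coordinates of $B$. Denote by $\mu_n(A\vert e)_j$ the supremum of the $\beta$ for which infinitely many rational $B$ of dimension $e$ satisfy $\psi_j(A,B)\le H(B)^{-\beta}$.

\begin{corollary}\label{corangles}
Let $A_s\subset\R^n$ be spanned by $d$ linearly independent vectors which depend analytically on $s\in U$.
\begin{enumerate}
\item If $(n,d)=(4,2)$ and the six Pl\"ucker coordinates of $A_s$ are linearly independent functions of $s$, then $\mu_4(A_s\vert2)_1\le4$ for almost every $s$.
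\item If the $A_s$ are Zariski dense in the Grassmannian, then for $1\le j\le\min(d,e)$ and almost every $s$,
\[\mu_n(A_s\vert e)_j\le\frac{e(n-e)+1}{j(n-d-e+j)}.\]
\end{enumerate}
\end{corollary}

Moshchevitin \cite{Mos} proved the bound $4$ for almost every plane of $\R^4$. The first assertion extends it to all nondegenerate analytic submanifolds, curves included, where Theorem \ref{thKM} only gives $6$.

Section \ref{secquad} deals with quadrics (Theorem \ref{thquad}) and recalls the nondivergence estimate used throughout. In Section \ref{secgen} we establish a criterion for weighted systems, from which Theorems \ref{thmain} and \ref{thprod} follow. Corollary \ref{corangles} is proved in Section \ref{secangles}, and Section \ref{seccomments} discusses the limits of these results.

\section{Approximation of a hyperplane by rational points of a quadric}\label{secquad}

In this section, $X$ is defined by a nonsingular integral quadratic form $Q$ in $N\ge3$ variables. Since $2N/3\le N-2$ for $N\ge6$, Theorem \ref{thquad} follows from the next two propositions. The second one is applied to the family of all linear forms.

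\begin{proposition}\label{propup}
One has $\mubar(X,1)\le\max(N-2,\,2N/3)$.
\end{proposition}

\begin{proposition}\label{proplow}
If $N\ge5$ and $X$ has a rational point, the linear forms $L$ with $\mu_X(L)\ge N-2$ form a set of positive Lebesgue measure.
\end{proposition}

The difficulty in Proposition \ref{propup} comes from the points $x$ for which the function $s\mapsto L_s(x)$ and its derivative are both small. When $U$ is an interval, write $L'_s$ for the derivative with respect to $s$, and for $\delta\in\mathcal D=\{1,\frac12,\frac14,\ldots\}$ define a norm on $\R^N$ by
\[\norm x_{s,\delta}=\max\left(\norm x,\ \delta^{-2}\abs{L_s(x)},\ \delta^{-1}\abs{L'_s(x)}\right).\]
These points are counted by the following lemma.

\begin{lemma}\label{lemcount}
Let $(L_s)$ be a nondegenerate family of linear forms on an interval $U$, and let $0<\theta<3/N$ and $a>N-2$. For almost every $s$, there exists $c>0$ such that
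\begin{equation}\label{eqcount}
\forall\delta\in\mathcal D,\ \forall T>0,\quad\#\{x\in X(\Z),\ \norm x_{s,\delta}\le T\}\le(cT\delta^\theta)^a.
\end{equation}
\end{lemma}

We first deduce Proposition \ref{propup}. As in \cite{BKM01}, the solutions are sorted by the size of the derivative.

\begin{proof}[Proof of Proposition \ref{propup}]
Let $\beta>\max(N-2,2N/3)$, and choose $\theta$ and $a$ as in Lemma \ref{lemcount} with $\beta>\max(a,2/\theta)$. We show that $\mu_X(L_s)\le\beta$ almost everywhere.

Assume first that $U$ is an interval. The statement is local, so after shrinking $U$ and multiplying $L_s$ by a constant we may assume that $U$ is bounded and that $\abs{L'_s(x)},\abs{L''_s(x)}\le\norm x$ for all $s$ and $x$. Fix an integer $c\ge1$ and let $U_c$ be the set of the $s$ which satisfy \eqref{eqcount}. For $H$ a power of $2$, put $\epsilon=H^{-\beta}$ and
\[E_H=\{s\in U_c,\ \exists x\in X(\Z),\ \norm x\le H,\ \abs{L_s(x)}\le\epsilon H\}.\]
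Any $s\in U_c$ with $\mu_X(L_s)>\beta$ lies in infinitely many $E_H$. By Lemma \ref{lemcount} and the Borel--Cantelli lemma, it is enough to show that the measures of the $E_H$ have a finite sum.

Let $s\in E_H$, let $x$ be a corresponding point, and let $\delta$ be the least element of $\mathcal D$ with $\delta\ge\max(\sqrt\epsilon,\abs{L'_s(x)}/H)$. Then $\norm x_{s,\delta}\le H$, so \eqref{eqcount} gives
\begin{equation}\label{eqrange}
(cH)^{-1/\theta}\le\delta\le1.
\end{equation}
Since $\beta>2/\theta$, this implies $\delta>2\sqrt\epsilon$ for large $H$. The minimality of $\delta$ then shows that
\begin{equation}\label{eqder}
\delta H/2<\abs{L'_s(x)}\le\delta H.
\end{equation}

Now fix $\delta$ in the range \eqref{eqrange}, and cut $U$ into $O(1/\delta)$ intervals $J$ of length at most $\delta/4$. In each $J$ which meets $U_c$, pick a point $s_J\in U_c$. Suppose that a pair $(s,x)$ as above, with $s\in J$, gives this value of $\delta$. By \eqref{eqder} and the bound on the second derivative, one has $\delta H/4\le\abs{L'_t(x)}\le5\delta H/4$ for all $t\in J$. Hence the set of $t\in J$ with $\abs{L_t(x)}\le\epsilon H$ has measure at most $8\epsilon/\delta$. Furthermore
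\[\abs{L_{s_J}(x)}\le\epsilon H+5\delta^2H/16\le2\delta^2H,\]
so $\norm x_{s_J,\delta}\le2H$. By \eqref{eqcount}, there are at most $(2cH\delta^\theta)^a$ such points $x$ for each $J$.

The contribution of $\delta$ to the measure of $E_H$ is therefore $O(\epsilon\delta^{-2}(H\delta^\theta)^a)$. This expression is monotonic in $\delta$, so it is largest at one end of the range \eqref{eqrange}. As there are $O(\log H)$ values of $\delta$, the measure of $E_H$ is
\[O\left(H^{-\beta}(H^a+H^{2/\theta})\log H\right),\]
which is summable over the powers of $2$.

Now let $U\subset\R^p$ be arbitrary, and let $B(s_0,2\rho)\subset U$ be a ball. The forms $L_s$ with $s\in B(s_0,\rho)$ span the dual of $\R^N$. Approximating a path through $N$ suitable points, we find a polynomial map $\gamma\colon[0,1]\to B(0,\rho)$ and $t_1,\ldots,t_N\in(0,1)$ such that the forms $L_{s_0+\gamma(t_i)}$ are independent. By analyticity, the forms $L_{s+\gamma(t_i)}$ are independent for almost every $s\in B(s_0,\rho)$. For such an $s$, the case of an interval gives $\mu_X(L_{s+\gamma(t)})\le\beta$ for almost every $t$. By Fubini's theorem, there is a $t$ such that $\mu_X(L_s)\le\beta$ for almost every $s\in B(s_0+\gamma(t),\rho)$. This ball is a neighbourhood of $s_0$.
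\end{proof}

The proof of Lemma \ref{lemcount} rests on two known results. The first is quantitative nondivergence.

\begin{theorem}[Kleinbock and Margulis, 1998]\label{thQND}
Let $\mathcal E$ be a finite-dimensional space of real analytic functions on $U$, and let $n\le n'$. Every point of $U$ is the centre of a ball $B$, relatively compact in $U$, for which there exist $C,\alpha>0$ with the following property. Let $g(s)$ be an $n'\times n$ matrix with entries in $\mathcal E$, of rank $n$ for every $s$, such that
\[\sup_{s\in B}\norm{g(s)v_1\wedge\cdots\wedge g(s)v_r}\ge1\]
for all $r\ge1$ and all linearly independent $v_1,\ldots,v_r\in\Z^n$. Then, for all $\epsilon>0$, the set of $s\in B$ for which $\norm{g(s)v}\le\epsilon$ for some $v\in\Z^n\setminus\{0\}$ has measure at most $C\epsilon^\alpha$.
\end{theorem}

This is Theorem 5.2 of \cite{KM}, applied to the invertible matrix $({}^t\!g\,g)^{1/2}$, which gives the same Euclidean norms as $g$ in every exterior power. Its hypothesis on $(C,\alpha)$-good functions holds uniformly by Proposition 3.4 of \cite{KM}, because the minors of $g$ lie in a fixed finite-dimensional space of analytic functions. The lower bound will be checked by means of the following remark.

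\begin{lemma}\label{lemcompact}
Let $\mathcal T$ be a finite set of $r$-tuples $(\ell_{1,s},\ldots,\ell_{r,s})$ of families of linear forms on $\R^n$. Assume that for every subspace $W\subset\R^n$ of dimension $r$, one of these tuples restricts to a basis of $W^*$ for some $s$. Then for every ball $B$ relatively compact in $U$, there exists $c>0$ such that
\[\max_{\mathcal T}\ \sup_{s\in B}\abs{\det(\ell_{i,s}(v_j))}\ge c\]
for all linearly independent $v_1,\ldots,v_r\in\Z^n$.
\end{lemma}

\begin{proof}
The left-hand side divided by $\norm{v_1\wedge\cdots\wedge v_r}$ defines a continuous function on the real Grassmannian. It is positive, because a nonzero analytic function cannot vanish on $B$. By compactness it has a positive minimum. Finally, $\norm{v_1\wedge\cdots\wedge v_r}\ge1$ for independent integer vectors.
\end{proof}

The second result is Theorem 2 of \cite{HB02}. What matters here is that its constant does not depend on the form.

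\begin{theorem}[Heath-Brown, 2002]\label{thHB}
Let $a>N-2$. An integral quadratic form of rank at least $3$ in $N$ variables has $O_{N,a}(R^a)$ primitive zeros in $[-R,R]^N$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lemcount}]
Let $\mathcal E$ be spanned by $1$ and the coefficients of $L_s$ and $L'_s$, and let $B$ be an interval given by Theorem \ref{thQND}. For a constant $c_0\ge1$, put
\[g_\delta(s)x=c_0\,\delta^{3/N}\left(x,\ \delta^{-2}L_s(x),\ \delta^{-1}L'_s(x)\right)\in\R^{N+2}.\]
Let $W\subset\R^N$ have dimension $r$. If $r=1$, some $L_s$ is nonzero on $W$. If $r\ge2$, take independent vectors $u,v\in W$. The analytic functions $L_s(u)$ and $L_s(v)$ are independent, so their Wronskian is not identically zero. Thus, for some $s$, the forms $L_s$ and $L'_s$ are independent on $W$, and $r-2$ coordinate forms complete them to a basis of $W^*$.

By Lemma \ref{lemcompact}, the supremum in Theorem \ref{thQND} is at least a constant times $c_0\delta^{3/N-2}$ if $r=1$, and at least a constant times $c_0^r\delta^{3r/N-3}$ if $r\ge2$. These exponents of $\delta$ are not positive, so for $c_0$ large the theorem applies to every $g_\delta$. We use it with $\epsilon=\delta^{3/N-\theta}$. By the Borel--Cantelli lemma, for almost every $s\in B$ there exists $c_1>0$ such that
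\[\forall\delta\in\mathcal D,\ \forall x\in\Z^N\setminus\{0\},\quad\norm x_{s,\delta}\ge c_1\delta^{-\theta}.\]

By reduction theory, $\Z^N$ has a basis $(v_1,\ldots,v_N)$, depending on $s$ and $\delta$, such that
\[\max_i\abs{y_i}\,\norm{v_i}_{s,\delta}\le c_2\norm{y_1v_1+\cdots+y_Nv_N}_{s,\delta}\]
for all $y\in\R^N$, where $c_2$ depends only on $N$. The points to be counted therefore give primitive zeros $y$ of the nonsingular form $Q(y_1v_1+\cdots+y_Nv_N)$ with $\max\abs{y_i}\le(c_2/c_1)T\delta^\theta$. Theorem \ref{thHB} gives \eqref{eqcount}.
\end{proof}

It remains to prove the lower bound, which is a standard second moment argument. For results of this kind on light cones, see \cite{KY}.

\begin{proof}[Proof of Proposition \ref{proplow}]
A rational change of variables does not affect the exponents, so we may assume that $Q=\sum a_ix_i^2$ with nonzero integers $a_i$. Let $S_H$ be the set of $x\in X(\Z)$ with $\norm x\le H$, taken up to sign. One has $\#S_H\asymp H^{N-2}$ for large $H$, by Theorem 5 of \cite{HB96} and M\"obius inversion.

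Any cube of side $P\ge1$ contains $O(P^{N-2})$ integer zeros of $Q$. Indeed, let $f(t)=\sum_{x}\omega(x)e^{2\pi itx^2}$, where $\omega$ is a trapezoidal majorant of an interval of length $P$. Weyl's bound (\cite{Bou}, Lemma 3.18) states that
\[\abs{f(b/h+z)}\ll Ph^{-1/2}(1+P^2\abs z)^{-1/2}\]
when $\gcd(b,h)=1$, $1\le h\le P$ and $\abs z\le1/(hP)$, uniformly in the position of the interval. As $N\ge5$, it gives $\int_0^1\abs f^N\ll P^{N-2}$. The assertion follows by orthogonality and H\"older's inequality.

Let $\psi(x,x')$ be the sine of the angle between $x$ and $x'$. It is at least $H^{-2}$ for distinct $x,x'\in S_H$. For $1/H\le\tau\le1$, the $x'\in S_H$ with $\psi(x,x')\le\tau$ lie in $O(1/\tau)$ cubes of side $\tau H$, so there are $O(\tau^{N-3}H^{N-2})$ of them. Hence
\[\sum_{x'\ne x}\psi(x,x')^{-1}\ll H^3+\sum_{\tau\in\mathcal D}\tau^{N-4}H^{N-2}\ll H^{N-2}.\]

Let $L$ be a standard Gaussian linear form and put $\epsilon=H^{2-N}$. The event $\abs{L(x)}\le\epsilon\norm x$ has probability $\asymp\epsilon$, and the events attached to $x\ne x'$ occur together with probability $O(\epsilon^2/\psi(x,x'))$. The number of $x\in S_H$ for which the event occurs thus has mean $\asymp1$ and a bounded second moment. By the Cauchy--Schwarz inequality, it is nonzero with probability $\gg1$. So, with positive probability, it is nonzero for infinitely many integers $H$. Almost surely $L$ vanishes at no nonzero integer point, and then $\mu_X(L)\ge N-2$.
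\end{proof}

\section{An upper bound on an arbitrary variety}\label{secgen}

Theorems \ref{thmain} and \ref{thprod} both come from a criterion for weighted systems. Let $(F_{1,s}),\ldots,(F_{q,s})$ be families of forms of the same degree $k$, and let $Z_i(s)$ be the set of common complex zeros of $F_{1,s},\ldots,F_{i,s}$. For an irreducible closed subset $Y$ of $X(\CC)$, put $c_0(Y)=0$ and
\[c_i(Y)=\dim Y-\min_{s\in U}\dim(Y\cap Z_i(s)).\]
By semicontinuity of the dimension, this minimum is attained outside a proper analytic subset of $U$, and so for almost every $s$.

\begin{theorem}\label{thweights}
Let $w_1\ge\cdots\ge w_q\ge0$ be such that
\begin{equation}\label{eqhyp}
\sum_{i=1}^qw_i\big(c_i(Y)-c_{i-1}(Y)\big)>k(\dim Y+1)
\end{equation}
for every irreducible closed subset $Y$ of $X(\CC)$. Then for almost every $s$ and every $C>0$, the system
\begin{equation}\label{eqsys}
\abs{F_{i,s}(x)}\le C\norm x^{k-w_i},\qquad1\le i\le q,
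\end{equation}
has only finitely many solutions $x\in X(\Z)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmain}]
No $Y$ is contained in the zero set of every $F_s$, so $c_1(Y)=1$. Theorem \ref{thweights} therefore applies with $q=1$ and any $w_1>k(D+1)$, which gives the first assertion. A nondegenerate family has no common zero, hence $\mubar(\PP^{N-1},k)\le kN$.

Conversely, the $k$-th powers of linear forms span the forms of degree $k$, so the family $F_s=(s_1x_1+\cdots+s_Nx_N)^k$, $s\in\R^N$, is nondegenerate. By Dirichlet's theorem, almost all its members have exponent at least $kN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thprod}]
We may assume that $D\ge1$ and, after raising the forms to suitable powers, that they all have degree $k$. Fix $\epsilon>0$ and put $r=\min(q,D)$. For almost every $s$, no $D+1$ of the forms have a common zero on $X$. By compactness, all but the $r$ smallest of the numbers $\abs{F_{i,s}(x)}/\norm x^k$ are then bounded below on $X(\Z)$.

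Let $x$ be a large solution, number the forms so that these quantities increase with $i$, and define $u_i\in[0,+\infty]$ by $\min(1,\abs{F_{i,s}(x)}/\norm x^k)=\norm x^{-u_i}$. Then $u_1+\cdots+u_r\ge k(D+1+\epsilon/2)$. Truncating the $u_i$ and rounding them down, we see that $x$ satisfies \eqref{eqsys} for these $r$ forms, with weights $w_1\ge\cdots\ge w_r\ge0$ such that $\sum w_i>k(D+1)$. The weights can be taken in a finite set which depends on neither $x$ nor $s$.

It is now enough to check \eqref{eqhyp} for each of these finitely many systems. Let $y=\dim Y$. General position gives $c_i(Y)=\min(i,y+1)$, so the left-hand side of \eqref{eqhyp} is the sum of the $\min(r,y+1)$ largest weights. Since $r\le D$, this is at least $\frac{y+1}{D+1}\sum w_i>k(y+1)$.
\end{proof}

We turn to Theorem \ref{thweights}. Replacing $X$ by its image under the Veronese embedding of degree $k$, and $w_i$ by $w_i/k$, we may assume that $k=1$. We then write $L_{i,s}$ for $F_{i,s}$.

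Let $S=\R[x_1,\ldots,x_N]$, graded by degree, and let $I\subset S$ be the homogeneous ideal of $X$. Following \cite{CZ,EF}, we work in a large degree $m$ with products of the given forms. Let $\mathcal P_m$ be the finite set of formal products
\[P=L_1^{\alpha_1}\cdots L_q^{\alpha_q}G,\]
where $G$ is a monomial in $x_1,\ldots,x_N$ of degree $m-\sum\alpha_i$. The \emph{weight} of $P$ is $w(P)=\sum\alpha_iw_i$, and $P_s\in S_m$ denotes its value at the parameter $s$. The heart of the proof is the following lemma. It concerns \emph{every} quotient of $S_m/I_m$, and this is why no exceptional set appears.

\begin{lemma}\label{lemkey}
Assume \eqref{eqhyp}. There exist $\lambda>1$ and $m\ge1$ with the following property. For every quotient $E$ of $S_m/I_m$ of dimension $r\ge1$, there exist $P_1,\ldots,P_r\in\mathcal P_m$ and $s\in U$ such that the images of $P_{1,s},\ldots,P_{r,s}$ form a basis of $E$ and
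\[w(P_1)+\cdots+w(P_r)\ge\lambda mr.\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thweights}]
Take $\lambda$ and $m$ from Lemma \ref{lemkey}, and fix $1<\lambda''<\lambda'<\lambda$. Let $V$ be the dual of $S_m/I_m$. Since $X$ is defined over $\Q$, the $\phi\in V$ which take integer values on all monomials form a lattice $\Lambda$ in $V$. Choose a basis of $\Lambda$ to identify it with $\Z^{\dim V}$. For $H$ a power of $2$, define
\[g_H(s)\colon V\to\R^{\mathcal P_m},\qquad\phi\mapsto\left(H^{w(P)-\lambda'm}\phi(P_s)\right)_{P\in\mathcal P_m}.\]
This map is injective because $\mathcal P_m$ contains all monomials. Its entries lie in a finite-dimensional space of analytic functions which does not depend on $H$. Let $B$ be a ball given by Theorem \ref{thQND}.

If $W\subset V$ has dimension $r$, then $W^*$ is a quotient of $S_m/I_m$. By Lemma \ref{lemkey}, Lemma \ref{lemcompact} applies to the $r$-tuples of elements of $\mathcal P_m$ of total weight at least $\lambda mr$. So there exists $c>0$ such that, for all independent $\phi_1,\ldots,\phi_r\in\Lambda$,
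\[\sup_{s\in B}\norm{g_H(s)\phi_1\wedge\cdots\wedge g_H(s)\phi_r}\ge cH^{(\lambda-\lambda')mr}.\]
This is at least $1$ for large $H$. By Theorem \ref{thQND} and the Borel--Cantelli lemma, for almost every $s\in B$ and all large $H$,
\begin{equation}\label{eqshort}
\forall\phi\in\Lambda\setminus\{0\},\quad\norm{g_H(s)\phi}>H^{(1-\lambda'')m}.
\end{equation}

Let $x\in X(\Z)$ satisfy \eqref{eqsys} for such an $s$, and choose $H$ with $H/2<\norm x\le H$. Evaluation at $x$ is a nonzero element $\phi_x$ of $\Lambda$. For all $P\in\mathcal P_m$ one has $\abs{P_s(x)}\ll H^{m-w(P)}$, with a constant independent of $x$. Hence $\norm{g_H(s)\phi_x}\ll H^{(1-\lambda')m}$. Comparing with \eqref{eqshort}, we find that $H$ is bounded.
\end{proof}

To prove Lemma \ref{lemkey}, we use the slope formalism of \cite{FW}. It was combined with nondivergence, for linear problems, in \cite{ABRS,BS}. Let $K$ be the field of fractions of the ring of real analytic functions on $U$. A \emph{filtered space} is a finite-dimensional real vector space $E$ with a decreasing, left-continuous family $(\Fil^tE)_{t\in\R}$ of $K$-subspaces of $E\otimes K$, equal to $E\otimes K$ for $t\le0$ and to $0$ for large $t$. Subspaces and quotients carry the induced filtrations, and $\Fil^t(E\otimes E')=\sum_{u}\Fil^uE\otimes\Fil^{t-u}E'$. Put
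\[\deg E=\int_0^\infty\dim_K\Fil^tE\,dt,\qquad\slope E=\frac{\deg E}{\dim E}.\]
The degree is additive with respect to a subspace and its quotient. The space $E$ is \emph{semistable} if no nonzero real subspace has a larger slope than $E$. We need the tensor product theorem of \cite{FW}, in the form given in \cite{DOR}, Theorem 1.2.1, for filtrations over a separable extension of the ground field.

\begin{theorem}[Faltings and W\"ustholz, 1994]\label{thtensor}
The tensor product of two semistable filtered spaces is semistable.
\end{theorem}

Let $\sigma(E)\ge0$ be the least slope of a nonzero real quotient of $E$, with $\sigma(0)=+\infty$. It exists because the subspaces and quotients of $E$ have only finitely many slopes.

\begin{lemma}\label{lemsigma}
Let $E$ and $E'$ be filtered spaces.
\begin{enumerate}
\item If a surjective linear map $E\to E'$ sends each $\Fil^tE$ into $\Fil^tE'$, then $\sigma(E')\ge\sigma(E)$.
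\item For any subspace $W\subset E$, one has $\sigma(E)\ge\min(\sigma(W),\sigma(E/W))$.
\item If $E\ne0$, there is a subspace $T\ne0$ of $E$ with $\sigma(T)\ge\slope E$.
\item One has $\sigma(E\otimes E')\ge\sigma(E)+\sigma(E')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), a quotient of $E'$ is also a quotient of $E$, and the filtration it receives from $E'$ contains the one it receives from $E$. For (2), a quotient of $E$ is an extension of a quotient of $E/W$ by the image of $W$, so it suffices to use (1) and additivity. For (3), take $T$ of maximal slope. For (4), the Harder--Narasimhan filtration writes $E$ as a successive extension of semistable spaces of slopes at least $\sigma(E)$, and likewise for $E'$. Slopes add under tensor products, so (4) follows from Theorem \ref{thtensor} and (2).
\end{proof}

Each $P\in\mathcal P_m$ defines an element of $S_m\otimes K$. Let $\Fil^tS_m$ be spanned by those of weight at least $t$. Then
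\begin{equation}\label{eqmult}
\Fil^tS_m\cdot\Fil^uS_h\subset\Fil^{t+u}S_{m+h}.
\end{equation}
Both sides of \eqref{eqhyp} take finitely many values. We can therefore fix $\lambda_1>1$ such that the left-hand side exceeds $\lambda_1(\dim Y+1)$ for every $Y$. The next lemma is a variant of the lower bounds for Hilbert and Chow weights in \cite{EF}.

\begin{lemma}\label{lemhilb}
Let $J\supset I$ be a homogeneous prime ideal of $S$ other than $(x_1,\ldots,x_N)$. Then $\slope(S_h/J_h)\ge\lambda_1h$ for all large $h$.
\end{lemma}

\begin{proof}
The complex zero set of $J$ is the union of an irreducible set $Y$ and its complex conjugate. Put $y=\dim Y$ and $c_i=c_i(Y)$, and fix an $s$ such that $\dim(Y\cap Z_i(s))=y-c_i$ for all $i$.

We choose real linear forms $M_1,\ldots,M_{y+1}$ one after the other, so that $M_j$ vanishes on no component of $Y\cap\{M_1=\cdots=M_{j-1}=0\}$. If $c_{i-1}<j\le c_i$, these components have dimension $y-j+1>y-c_i$, so none of them lies in $Z_i(s)$. In that case we can take $M_j$ in the span of $L_{1,s},\ldots,L_{i,s}$, and we put $v_j=w_i$. If $j>c_q$, we put $v_j=0$. Then
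\[v_1+\cdots+v_{y+1}=\sum_iw_i(c_i-c_{i-1})>\lambda_1(y+1).\]

The $M_j$ have no common zero on $Y$ or on its conjugate. Hence $S/J$ is a finitely generated graded module over the polynomial ring $R=\R[M_1,\ldots,M_{y+1}]$, which embeds in it. Let $G_1,\ldots,G_b$ be a maximal $R$-linearly independent family of homogeneous elements of $S/J$. The products $M_1^{\gamma_1}\cdots M_{y+1}^{\gamma_{y+1}}G_l$ of degree $h$ are linearly independent over $\R$. Their number is $(1+o(1))\dim(S_h/J_h)$, because the quotient of $S/J$ by $\bigoplus RG_l$ is a torsion $R$-module.

Since $w_1\ge\cdots\ge w_q$, such a product is a linear combination of the $P_s$ with $w(P)\ge\sum\gamma_jv_j$. Specialising at $s$ cannot increase a rank. Therefore $\dim_K\Fil^t(S_h/J_h)$ is at least the number of these products with $\sum\gamma_jv_j\ge t$. For a fixed $l$, each exponent $\gamma_j$ has mean value $(h-\deg G_l)/(y+1)$. Integrating over $t$, we obtain
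\[\slope(S_h/J_h)\ge(1+o(1))\,\frac{v_1+\cdots+v_{y+1}}{y+1}\,h,\]
and the lemma follows.
\end{proof}

It remains to pass from the slope of each subvariety to the slope of every quotient. We do so by an induction modelled on the proof of Zhang's arithmetic Nakai--Moishezon criterion \cite{Zha}.

\begin{proof}[Proof of Lemma \ref{lemkey}]
For a homogeneous ideal $J$, write $\sigma_m(J)=\sigma(S_m/J_m)$.

\begin{claim}\label{claim}
For every homogeneous ideal $J\supset I$, there exists a constant $C_J$ such that $\sigma_m(J)\ge\lambda_1m-C_J$ for all $m\ge0$.
\end{claim}

Suppose that the claim is false. As $S$ is Noetherian, there is a maximal counterexample $J$. The claim is clear when $S_m/J_m=0$ for large $m$, so $J$ is neither $S$ nor $(x_1,\ldots,x_N)$.

Assume first that $J$ is not prime. There is then a homogeneous $f$, of degree $h$ say, such that both $J'=J+(f)$ and $J''=\{g\in S,\ fg\in J\}$ strictly contain $J$. For $m\ge h$, multiplication by $f$ maps $S_{m-h}/J''_{m-h}$ onto $J'_m/J_m$, and it respects the filtrations by \eqref{eqmult}. Parts (1) and (2) of Lemma \ref{lemsigma} give
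\[\sigma_m(J)\ge\min\big(\sigma_{m-h}(J''),\ \sigma_m(J')\big).\]
The claim holds for $J'$ and $J''$, hence for $J$. This is a contradiction.

So $J$ is prime. By Lemma \ref{lemhilb} and Lemma \ref{lemsigma} (3), there exist $h\ge1$ and a nonzero subspace $T\subset S_h/J_h$ with $\sigma(T)\ge\lambda_1h$. Let $J'\supsetneq J$ be the inverse image in $S$ of the ideal generated by $T$. For $m\ge h$, multiplication
\[T\otimes(S_{m-h}/J_{m-h})\longrightarrow J'_m/J_m\]
is surjective and respects the filtrations. Parts (1), (2) and (4) of Lemma \ref{lemsigma}, with the claim for $J'$, give
\[\sigma_m(J)\ge\min\big(\lambda_1h+\sigma_{m-h}(J),\ \lambda_1m-C_{J'}\big).\]
Since $\sigma_m(J)\ge0$ for $m<h$, induction on $m$ shows that the claim holds for $J$ with $C_J=\max(C_{J'},\lambda_1h)$. This second contradiction proves Claim \ref{claim}.

Now choose $1<\lambda<\lambda_1$. By the claim for $J=I$, there exists $m\ge1$ with $\sigma_m(I)\ge\lambda m$. Let $E$ be a quotient of $S_m/I_m$ of dimension $r\ge1$. Go through $\mathcal P_m$ by decreasing weight, and keep each element whose image in $E\otimes K$ is independent of those already kept. This produces a basis $P_1,\ldots,P_r$ of $E\otimes K$ of total weight $\deg E\ge\lambda mr$. Its determinant in a real basis of $E$ is a nonzero analytic function, so it is nonzero at some $s\in U$.
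\end{proof}

\section{Application to the angles between subspaces}\label{secangles}

We now prove Corollary \ref{corangles}. As in Joseph's work on planes of $\R^4$ (\cite{Jos}, Section 2), an angle is bounded below by linear forms in the Pl\"ucker coordinates of the rational subspace, to which a theorem on manifolds is then applied. Our theorems allow the Pl\"ucker relations to be used in this second step.

Let $X\subset\PP(\Lambda^e\Q^n)$ be the Grassmannian, of dimension $D=e(n-e)$. Let $a_1(s),\ldots,a_d(s)$ be the given basis of $A_s$. Denote by $L_{1,s},\ldots,L_{q,s}$ the coordinates of the linear maps
\[\eta\mapsto a_{i_1}(s)\wedge\cdots\wedge a_{i_{d-j+1}}(s)\wedge\eta,\qquad i_1<\cdots<i_{d-j+1}.\]
Let $\eta\in X(\Z)$ represent the rational subspace $B$. The singular values of the orthogonal projection $A_s\to B^\perp$ are the $\psi_i(A_s,B)$, together with $1$ repeated $d-\min(d,e)$ times. The product of the $d-j+1$ largest ones is at most $\psi_j(A_s,B)$. Hence there is a constant $C_s$, independent of $B$, such that
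\begin{equation}\label{eqangle}
\abs{L_{i,s}(\eta)}\le C_s\,\psi_j(A_s,B)\,\norm\eta,\qquad\text{where }\norm\eta=H(B).
\end{equation}

\begin{proof}[Proof of Corollary \ref{corangles}]
In case (1), $X$ is a smooth quadric of $\PP^5$, $q=1$, and the family $(L_{1,s})$ is nondegenerate. By \eqref{eqangle} and Theorem \ref{thquad}, one has $\mu_4(A_s\vert2)_1\le\mu_X(L_{1,s})\le4$ for almost every $s$.

In case (2), the common zeros of the $L_{i,s}$ on $X(\CC)$ form the Schubert variety of the subspaces which meet $A_s\otimes\CC$ in dimension at least $j$. Its codimension is $c=j(n-d-e+j)\le D$. Let $Y\subset X(\CC)$ be closed and irreducible, of dimension $y$. By Kleiman's theorem (\cite{Kle}, Theorem 2), a general translate of this Schubert variety either misses $Y$ or meets it in dimension $y-c$. Since the $A_s$ are Zariski dense, $c_q(Y)\ge\min(c,y+1)$. So \eqref{eqhyp} holds when all the weights are equal to a number $w>(D+1)/c$. Theorem \ref{thweights} and \eqref{eqangle} then give $\mu_n(A_s\vert e)_j\le w$ for almost every $s$.
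\end{proof}

\section{Remarks on the exponents obtained}\label{seccomments}

The forms which show that Theorem \ref{thmain} is optimal are powers of linear forms. One might hope that the generic bound $N$ holds once singular forms are excluded. This is false for $N\ge3$ and $k\ge3$, and also for quadratic forms in an odd number of variables.

\begin{proposition}\label{propsmooth}
Let $N\ge3$ and $k\ge2$. There exists a nondegenerate family of forms of degree $k$ in $N$ variables, almost all members of which are nonsingular and have exponent at least $k\lceil N/2\rceil$ on $\PP^{N-1}$.
\end{proposition}

\begin{proof}
Put $r=\lceil N/2\rceil$ and consider the family of all real forms
\[\ell(x_1,\ldots,x_r)^k+x_{r+1}G_{r+1}+\cdots+x_NG_N,\]
where $\ell$ is linear and the $G_i$ have degree $k-1$. It spans the forms of degree $k$. Dirichlet's theorem, applied to $\ell$ on $\Z^r\times\{0\}$, gives the lower bound for the exponent.

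Now take $\ell$ proportional to $x_1$. By Bertini's theorem, a general such form is nonsingular outside the linear space $\Pi=\{x_1=x_{r+1}=\cdots=x_N=0\}$, which has dimension $r-2$. A singular point on $\Pi$ would be a common zero of the $G_i$, and $N-r\ge r-1$ general forms have no common zero there. So the discriminant is not identically zero on the family.
\end{proof}

Problem \ref{pb} remains open for a general variety $X$. For quadrics in four and five variables, Proposition \ref{propup} gives $8/3$ and $10/3$, and we do not know whether these can be replaced by $2$ and $3$. Nor do we claim that Corollary \ref{corangles} (2) is optimal. The argument of Section \ref{secquad} needs a count of rational points which is uniform in the choice of integer coordinates, and it never gives an exponent below $2N/3$. This is too large for Grassmannians in general, and it is just enough for the planes of $\R^4$.

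\end{document}
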